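\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Sp}{\mathbf S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ph}{\varphi}
\newcommand{\lc}{\epsilon}
\newcommand{\conn}{\leftrightarrow}

\title{An Exponential Bound on the Correlation Length of the\\
Two-Dimensional Quantum Heisenberg Ferromagnet}
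\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the correlation length of the nearest-neighbour quantum Heisenberg
ferromagnet on \(\Z^2\). For every spin \(S\),
\[
 \limsup_{\beta\to\infty}\beta^{-1}\log\xi(\beta)\leq\frac{8\pi}{3}S^2 .
\]
Takahashi's modified spin-wave theory predicts the limit \(2\pi S^2\), so
the bound has the predicted form and its exponent is too large by a factor
\(4/3\). It is derived from a theorem for every finite-range
\(\mathrm{SU}(2)\)-invariant quantum spin system in the plane: charged
correlations are negligible beyond the distance
\(\exp((4\pi+o(1))\rho\beta)\), where \(\rho\) is the bare spin stiffness.
For the antiferromagnet with \(S\geq1\) we obtain
\(\log\xi(\beta)\asymp\beta\). The proof rests on a non-perturbative
renormalization inequality for the stiffness, whose constant is Polyakov's
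one-loop coefficient.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

At low temperature the Heisenberg ferromagnet resembles a dilute gas of
magnons. In two dimensions there is no magnetic order
\cite{MerminWagner1966}, yet free magnons still give the leading free
energy. This was predicted by Takahashi \cite{Takahashi1986}. The upper
bound is due to Napi\'orkowski and Seiringer
\cite{NapiorkowskiSeiringer2021} and the lower bound to Klippel
\cite{Klippel2026}.

The leading free energy is determined by wavelengths of order
\(\sqrt\beta\). Takahashi's theory also predicts the much larger scale on
which the magnons destroy the order,
\begin{equation}
 \log\xi(\beta)\sim2\pi S^2\beta .
 \label{eq:takahashi}
\end{equation}
The same exponent follows from Polyakov's renormalization group
\cite{Polyakov1975,KopietzChakravarty1989}, according to which the spin
stiffness, measured in units of the temperature, loses a fixed amount
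whenever the length scale is doubled. Chakravarty, Halperin and Nelson
predicted an analogous law for the antiferromagnet \cite{CHN1989}.

For the quantum models, the best upper bound in the literature known to us
is a power law \(|x|^{-c/\beta}\) \cite{KomaTasaki1992,BFU2017}. It uses
only an abelian subgroup of the symmetry and does not show that \(\xi\) is
finite. For the classical \(O(N)\) models with \(N\geq3\), exponential decay
at all temperatures was proved recently
\cite{OpenAIDecay,DingHuangYang2026,Li2026}, and for \(N=4\) the mass is
known to be of order \(\sqrt\beta e^{-\pi\beta}\) \cite{OpenAIMass}. The
short proof in \cite{Li2026}, for example, uses the Ginibre and FKG
inequalities, which are not available for quantum Heisenberg spins.

Let \(\Lambda\) be a finite subset of \(\Z^2\) or a torus of even side
length, with a spin \(S\in\{\frac12,1,\frac32,\ldots\}\) at each site.
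Lattice distances are taken in the supremum norm. The ferromagnet and the
antiferromagnet have the Hamiltonians
\[
 H^{\mathrm F}_\Lambda:=\sum_{\langle x,y\rangle}
 \bigl(S^2-\Sp_x\cdot\Sp_y\bigr),
 \qquad
 H^{\mathrm{AF}}_\Lambda:=\sum_{\langle x,y\rangle}\Sp_x\cdot\Sp_y .
\]
Write \(\langle\cdot\rangle\) for the Gibbs state at inverse temperature
\(\beta\). We define \(\xi_{\mathrm F}(\beta)\) and
\(\xi_{\mathrm{AF}}(\beta)\) as the smallest \(\xi\leq\infty\) such that
\[
 |\langle\Sp_x\cdot\Sp_y\rangle|\leq6S^2e^{-|x-y|/\xi}
 \qquad\text{for all \(\Lambda\) and all \(x\ne y\) in \(\Lambda\).}
\]

\begin{theorem}[Correlation length]
\label{thm:heisenberg}
For every \(S\) and \(\varepsilon>0\) there is \(C<\infty\) such that, for
all \(\beta>0\),
\[
 \xi_{\mathrm F}(\beta)\leq Ce^{(\frac{8\pi}3S^2+\varepsilon)\beta},
 \qquad
 \xi_{\mathrm{AF}}(\beta)\leq Ce^{(\frac{8\pi}3S(S+1)+\varepsilon)\beta}.
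\]
If \(S\geq1\), there is also \(c>0\) with
\(\xi_{\mathrm{AF}}(\beta)\geq e^{c\beta}\) for all large \(\beta\).
\end{theorem}

The lower bound is a short consequence of known infrared bounds. The upper
bounds come from a statement about all isotropic magnets. Let
\(H=\sum_{X\subset\Lambda}h_X\), where the self-adjoint terms \(h_X\) have
bounded norm and diameter and commute with the total spin. We assume
neither translation invariance nor any sign condition. Put
\(S^a(f):=\sum_xf(x)S_x^a\), and let \(\rho>0\) be such that
\begin{equation}
 \frac13\sum_{a=1}^3\bigl[S^a(f),[H,S^a(f)]\bigr]
 \leq\rho\,\|\nabla f\|^2,
 \qquad
 \|\nabla f\|^2:=\sum_{\langle x,y\rangle}(f(x)-f(y))^2,
 \label{eq:rho}
\end{equation}
for all real \(f\) on \(\Z^2\), or on the torus. Thus \(\rho\) is the bare
stiffness, averaged over the three axes. A ferromagnetic bond contributes
\(\frac23(f(x)-f(y))^2\,\Sp_x\cdot\Sp_y\) to the left-hand side. We may
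therefore take \(\rho=\frac23S^2\) for the ferromagnet and
\(\rho=\frac23S(S+1)\) for the antiferromagnet.

\begin{theorem}[One-loop bound for isotropic magnets]
\label{thm:general}
For every \(\varepsilon\in(0,1]\) there are \(c,t_0>0\), depending also on
\(S\), \(\rho\) and the bounds on the interaction, with the following
property. Let \(t\geq\max\{t_0,(4\pi+\varepsilon)\rho\beta\}\). Let \(O_1\)
be supported within distance \(e^{t/2}\) of a site \(y\), with
\([S^3_{\mathrm{tot}},O_1]=qO_1\) for an integer \(q\ne0\). Let \(O_2\) be
supported at distance at least \(e^t\) from \(y\). Then
\[
 |\langle O_1O_2\rangle|\leq t^{-ct}\,\|O_1\|\,\|O_2\|.
\]
In particular,
\(\sum_x|\langle\Sp_x\cdot\Sp_y\rangle|\leq Ce^{(8\pi+2\varepsilon)\rho\beta}\)
for all \(\beta\), \(\Lambda\) and \(y\).
\end{theorem}

One should not expect a better constant than \(4\pi\) in this generality.
For the classical \(O(4)\) model, with \(\mathrm{SU}(2)\) acting on the
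three-sphere by left multiplication, the analogue of \eqref{eq:rho} gives
\(\rho=1/4\), and \(4\pi\rho\beta=\pi\beta\) is the exact exponent found in
\cite{OpenAIMass}. For a collinear magnet the predicted constant is
\(3\pi\). Our argument does not use collinearity and does not prove
\eqref{eq:takahashi}. We also prove no lower bound on \(\xi_{\mathrm F}\).

The main estimate is Theorem~\ref{thm:step}. We regard \(e^{-\beta H/2}\) as
a vector and correct the generators of slowly varying rotations by local
terms, so that they annihilate it. The size of their adjoints is a
stiffness \(b\), initially \(\rho\beta\). Subtracting cross products of
these generators, spread over \(n\) logarithmic units of length, gives new
generators whose stiffness \(b'\) satisfies
\begin{equation}
 \frac1{b'}\geq\frac1b+\frac{n}{(4\pi+o(1))\,b^2}.
 \label{eq:intro-flow}
\end{equation}
A single application would need \(n\asymp\beta^2\) to make \(b'\) small.
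The new generators, however, obey the same axioms as the old ones. We can
therefore iterate with \(n\ll b\), where \eqref{eq:intro-flow} reads
\(b'\leq b-n/4\pi\) to leading order. For the Heisenberg models, a
Lee--Yang inequality then turns Theorem~\ref{thm:general} into exponential
decay.

Several ingredients have earlier sources. The idea of producing a twist
from commutators of rotations about different axes, spread over many
scales, is to our knowledge due to \cite{OpenAIDecay}. The bare generators
use Hastings' belief propagation filter \cite{Hastings2007}. The proof of
Lemma~\ref{lem:homogenization} is modelled on the ellipsoidal bound for the
Gribov region \cite{DellAntonioZwanziger1989}.
Section~\ref{sec:heisenberg} uses a finite-size criterion of Simon--Lieb
type \cite{Simon1980,Lieb1980}. Stable polynomials were applied to the
same loop model in the proof of ferromagnetic order for \(d\geq3\)
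\cite{OpenAIOrder}.

\section{Local rotations that annihilate the Gibbs state}
\label{sec:generators}

This section introduces the class of operators on which the renormalization
acts, and shows that the Gibbs state supplies a first member of the class
with stiffness \(\rho\beta\).

From now on \(t\) is large and \(\beta\leq Ct\). Constants \(C,c\) may
depend on the fixed parameters, and all estimates, including those written
with \(o(\cdot)\), are uniform in \(\beta\) and \(\Lambda\). We call a
number \emph{moderate} if it is at most \(\exp((\log t)^C)\). The letter
\(\eta\) stands for a quantity of size at most \(e^{-c\sqrt t}\), so it
absorbs moderate factors. Lengths are rounded to integers, and
\[
 \ell^+:=\ell e^{\sqrt t},\qquad\ell^{++}:=\ell e^{2\sqrt t},\qquad
 U(z,r):=\{x:|x-z|\leq r\}.
\]
All test functions will be supported in \(U(y,e^t/2)\), so tori need no
separate treatment.

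Let \(\cC\) be the class of finitely supported real functions with
\(|f|\leq1\) and \(\|\nabla f\|\leq1\). Let \(\cS_r\) consist of the
functions \(x\mapsto F((x-z)/r)\), where \(F\) is supported in \([-1,1]^2\)
and its derivatives of order at most two are bounded by one. If this is
required only up to order one, we write \(\cS^1_r\). For such functions
\(\nabla f(x)\) denotes the continuum gradient. A \emph{profile} is a
function in \(C_c^\infty(\R^2)\) that does not depend on \(t\).

\subsection{Generator systems and their stiffness}
\label{subsec:systems}

We work in the Hilbert--Schmidt space of the spin system, which is again a
tensor product over the sites. Write \(X^L\) and \(X^R\) for left and right
multiplication by \(X\), and set
\[
 \psi:=\frac{e^{-\beta H/2}}{(\Tr e^{-\beta H})^{1/2}},
 \qquad
 D^a:=-\mathrm i\bigl((S^a_{\mathrm{tot}})^L-(S^a_{\mathrm{tot}})^R\bigr).
\]
Then \(\langle X\rangle=\langle\psi,X^L\psi\rangle\). An operator is a
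\emph{scalar} if it commutes with every \(D^a\). A triple \(V\) is a
\emph{vector operator} if \([D^a,V^b]=\lc_{abc}V^c\). Indices attached to
\(\lc_{abc}\) are summed when repeated. Every vector operator satisfies
\(\sum_a[D^a,V^a]=0\).

A \emph{generator system of range \(\ell\)} is a family
\(A^a(f)=\sum_xf(x)A_x^a\) with the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item Each \(A_x\) is a vector operator, and \(A^a(1)=D^a\).
\item \(A_x^a\) is supported in \(U(x,\ell)\), and
\(\|A_x^a\|\leq\exp(t^{3/2})\).
\item \(\|A^a_x\psi\|\leq\exp(-t^5)\).
\end{enumerate}
We write \(A^\#\) for a component of \(A\) or its adjoint, and call products
of such operators \emph{words}. If \(f\) equals a constant \(f_0\) within
distance \(\ell\) of the support of \(T\), then
\begin{equation}
 [A^a(f),T]=f_0[D^a,T],\qquad[A^a(f)^*,T]=-f_0[D^a,T].
 \label{eq:local-rotation}
\end{equation}
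We consider only the bare system constructed below, which has generation
\(j=0\), and its descendants under Theorem~\ref{thm:step}, up to generation
\(J:=\lfloor10\log\log t\rfloor\).

Boundary conditions are encoded as follows. A unit vector \(\ph\) is
\emph{admissible on \(U\)} if \(\ph=O\psi\), where \(O\) commutes with all
scalars supported in \(U\) and \(\|O\|\leq\exp(t^4-jt^3)\). Applying this to
the scalar \(\sum_a(A_x^a)^*A_x^a\) gives
\(\|A^a_x\ph\|\leq\exp(-t^5/4)\) whenever \(U(x,\ell)\subset U\).

We write this relation as \(A_x^a\ph=0\), and similarly for other errors of
this size. The convention is harmless. Each use involves words of length at
most \((\log t)^C\), whose norms add up to at most \(\exp(t^2)\), and each
estimate below tolerates an additive error \(\eta\).

Put \(K(f,g):=\sum_a[A^a(f),A^a(g)^*]=\sum_{x,y}f(x)g(y)K_{xy}\). By (G1),
\(K(1,g)=K(f,1)=0\). Hence, for every vector \(\chi\),
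\begin{gather}
 K(f,f)=-\frac12\sum_{x,y}(f(x)-f(y))^2K_{xy},
 \label{eq:K-gradient}\\
 \sum_a\|A^a(f)^*\chi\|^2
 =\langle\chi,K(f,f)\chi\rangle+\sum_a\|A^a(f)\chi\|^2 .
 \label{eq:creation}
\end{gather}
The \emph{stiffness} of the system is the functional
\begin{equation}
 E(g):=\sup\sum_a\|A^a(g)^*\ph\|^2,\qquad g\in\cS_{\ell^+}.
 \label{eq:stiffness}
\end{equation}
The supremum runs over the translates of \(g\) and over all \(\ph\) that are
admissible on the concentric square of radius \(10\ell^+\).

\subsection{The bare system}
\label{subsec:bare}

Let \(\Omega X:=\frac\beta4[H,X]\) and \(\vartheta:=\tanh\Omega\). Since
\(X\psi=\psi\,e^{2\Omega}X\) and \(e^{2\Omega}(1-\vartheta)=1+\vartheta\),
the operator
\[
 \fa(X):=(X-\vartheta X)^L-(X+\vartheta X)^R
\]
annihilates \(\psi\). The function \(\tanh(x)/x\) is the Fourier transform
of a finite measure with exponential tails. In
\[
 \vartheta S^a(f)=\frac\beta4\sum_X\frac{\tanh\Omega}{\Omega}\,[h_X,S^a(f)]
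\]
replace \(\Omega\), separately for each \(X\), by its restriction to the
terms of \(H\) within distance \(t^8/2\) of \(X\). By the Lieb--Robinson
bound \cite{LiebRobinson1972}, whose velocity is here at most \(Ct\), each
term changes by at most \(e^{-ct^7}\|f\|_\infty\). Each term still vanishes
for constant \(f\). Thus \(-\mathrm i\,\fa(S^a(f))\), with this
replacement, is a generator system of range \(\ell_0=t^8\). We call it the
bare system. It satisfies
\begin{equation}
 \|A_x^a\|\leq Ct,\qquad\|A^a_x\psi\|\leq\exp(-t^6).
 \label{eq:bare-norms}
\end{equation}

\begin{lemma}
\label{lem:bare-stiffness}
The bare system satisfies \(E(g)\leq3\rho\beta\|\nabla g\|^2+\eta\).
\end{lemma}

\begin{proof}
All operators below are built from operators near the support of \(g\) by
applying \(\Omega\), \(\tanh(\Omega)/\Omega\),
\((\Omega\pm\mathrm i\pi n)^{-1}\) with \(n\geq1\), and
\(e^{\mathrm iu\Omega}\) with \(|u|\leq t^6\). The Fourier kernel of the
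resolvent is bounded by \(e^{-\pi n|u|}\). By the Lieb--Robinson bound,
these operators are supported in the square where \(\ph\) is admissible, up
to errors covered by our convention. The errors are summable in \(n\),
because the resolvents occur in pairs.

Let \(Y\) be such an operator, invariant under rotations. Then \(\fa(Y)\)
and \(\fa(Y^*)\) are scalars that annihilate \(\psi\), so they annihilate
\(\ph\). We have
\[
 \fa(Y)+\fa(Y^*)^*=2(Y^L-Y^R),\qquad
 \fa(Y)-\fa(Y^*)^*=-2\bigl((\vartheta Y)^L+(\vartheta Y)^R\bigr).
\]
Hence \(\nu(Y):=\langle\ph,Y^L\ph\rangle=\langle\ph,Y^R\ph\rangle\) and
\(\nu(\vartheta Y)=0\). Now use the expansion
\begin{equation}
 x=\tanh x\,\Bigl(1+\sum_{n\geq1}|p_n(x)|^2\Bigr),
 \qquad p_n(x):=\frac{\sqrt2\,x}{x+\mathrm i\pi n}.
 \label{eq:matsubara}
\end{equation}
It shows that \(\nu(\Omega Y)=0\), so \(\nu\) is invariant under
\(e^{\mathrm iu\Omega}\).

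For a function \(q\) put \(I(q):=-4\sum_a\nu([q(\Omega)S^a(g),S^a(g)])\).
Let \(p=1\) or \(p=p_n\), and \(X^a:=p(\Omega)S^a(g)\). The scalar
\(\sum_a\fa(X^a)^*\fa(X^a)\) annihilates \(\ph\). By the invariance of
\(\nu\) and the identity \((1-\vartheta)^2-(1+\vartheta)^2=-4\vartheta\),
\[
 0\leq\sum_a\|\fa(X^a)^*\ph\|^2
 =\sum_a\langle\ph,[\fa(X^a),\fa(X^a)^*]\ph\rangle=I(|p|^2\tanh).
\]
The quantity to be estimated is \(I(\tanh)\). By \eqref{eq:matsubara} it is
at most \(I(x)=\beta\sum_a\nu([S^a(g),[H,S^a(g)]])\), and \eqref{eq:rho}
applies.
\end{proof}

\section{Bounds on products of generators}
\label{sec:words}

We need two kinds of bounds on words. A crude one controls the errors of
Taylor expansions. A sharp one shows that each smooth generator costs the
square root of the stiffness.

Put \(Q_j:=100\cdot4^{J-j}\leq(\log t)^C\). A system of generation \(j\) is
\emph{tame} if there is a moderate \(M\) such that
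\begin{equation}
 \|A^\#(f_1)\cdots A^\#(f_n)\ph\|\leq M\qquad(n\leq Q_j)
 \label{eq:tame}
\end{equation}
whenever the \(f_i\in\cC\) are supported in a square and \(\ph\) is
admissible on the \(\ell^+\)-neighbourhood of that square.

\subsection{Commutators close at third order}
\label{subsec:closure}

Consider a nested commutator
\([A^\#(f_1),[A^\#(f_2),[A^\#(f_3),A^\#(f_4)]]]\). Its kernel vanishes
unless \(x_1,\ldots,x_4\) are within distance \(8\ell\) of each other. Sum
this kernel against
\begin{equation}
 f_4(x_4)\prod_{i=1}^3\bigl(f_i(x_i)-f_i(x_4)\bigr)
 \label{eq:third-difference}
\end{equation}
and call the result the \emph{remainder}. Expanding the product gives the
original commutator and seven further terms. In each of these, some \(f_i\)
with \(i\leq3\) is replaced by \(1\). The corresponding operator is
\(\pm D^a\), which only rotates the other entries. Thus, up to the
remainder, a commutator of length four is a sum of boundedly many
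commutators of length at most three, whose entries are products of the
\(f_i\). The next lemma turns this into norm bounds.

\begin{lemma}
\label{lem:closure}
Let \(\ph\) be a unit vector and \(\cG\) a bounded set of operators. Let
\(\cL\) consist of the nested commutators of length one, two or three of
elements of \(\cG\cup\cG^*\). Put
\[
 \cX_n:=\{Z_1\cdots Z_k\ph:0\leq k\leq n,\ Z_i\in\cL\},
 \qquad\mu_n:=\sup_{\chi\in\cX_n}\|\chi\|.
\]
Suppose that, for some \(\Theta\geq1\) and all \(n\leq N+1\),
\(\chi\in\cX_n\) and \(G,G'\in\cG\),
\begin{align}
 \|G\chi\|+\|G'G\chi\|&\leq\Theta\mu_n,
 \label{eq:closure-a}\\
 \|G^*\chi\|&\leq\Theta\Bigl(1+\|\chi\|+\sup_{G''\in\cG}\|G''\chi\|\Bigr).
 \label{eq:closure-b}
\end{align}
Then \(\mu_{N+1}\leq(2\Theta)^C\mu_N\), with a universal \(C\).
\end{lemma}

\begin{proof}
Write \(\lesssim\) for inequalities up to factors \((2\Theta)^C\). The
hypotheses give \(\|G^\#\chi\|\lesssim\mu_n\) on \(\cX_n\) for
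\(n\leq N+1\). Fix \(\chi\in\cX_N\). If \(Z=[G_1^\#,G_2^\#]\), expand the
second \(Z\) in \(\langle Z\chi,Z\chi\rangle\) and move one factor to the
left. Since \(Z\chi\in\cX_{N+1}\), this gives
\(\|Z\chi\|^2\lesssim\mu_{N+1}\mu_N\).

Next, \(GG_2^\#\chi=[G,G_2^\#]\chi+G_2^\#G\chi\). The last term is
\(\lesssim\mu_N\) by \eqref{eq:closure-b} and \eqref{eq:closure-a}. Applying
\eqref{eq:closure-b} to \(G_2^\#\chi\), we get
\(\|G_1^\#G_2^\#\chi\|\lesssim(\mu_{N+1}\mu_N)^{1/2}\). If \(Z\) has length
three, moving one factor to the left therefore gives
\(\|Z\chi\|^2\lesssim\mu_{N+1}(\mu_{N+1}\mu_N)^{1/2}\). Altogether
\(\mu_{N+1}^2\lesssim\mu_{N+1}^{3/2}\mu_N^{1/2}\), which is the claim.
\end{proof}

\begin{lemma}
\label{lem:bare-tame}
The bare system is tame.
\end{lemma}

\begin{proof}
Let \(\cG\) consist of the \(A^a(f)\) with \(f\in\cC\) supported in the
given square. By \eqref{eq:K-gradient} and \eqref{eq:bare-norms},
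\(\|K(f,f)\|\leq t^C\). Thus \eqref{eq:creation} gives
\eqref{eq:closure-b}.

For \eqref{eq:closure-a}, commute \(G\) and then \(G'\) to the right, where
they annihilate \(\ph\). Each commutator \([G,Z]\) with \(Z\in\cL\) is a
bounded combination of elements of \(\cL\), plus possibly a remainder. By
\eqref{eq:third-difference}, the remainder is a sum of operators with
supports of diameter at most \(C\ell_0\), whose norms add up to at most
\(t^C\). Move these to the far left. Commuting an operator whose support
has diameter \(d\) with an element of \(\cL\) multiplies its norm by at
most \(t^Cd^2\) and increases \(d\) by at most \(C\ell_0\). Hence
\eqref{eq:closure-a} holds for \(N\leq Q_0\) with
\(\Theta=(tQ_0)^{CQ_0}\). Lemma~\ref{lem:closure} gives
\(\mu_{Q_0}\leq(2\Theta)^{CQ_0}\), which is moderate.
\end{proof}

\subsection{From stiffness to operator bounds}
\label{subsec:transfer}

For the rest of this section let \(A\) be tame, with \(E\leq B\) on
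\(\cS_{\ell^+}\). Write \(T\approx T'\) if \(T-T'\) is a linear combination
of words of bounded length with entries in \(\cC\), and the coefficients
have total modulus at most \(\eta\). By \eqref{eq:tame}, we may then replace
\(T\) by \(T'\) inside a short word applied to \(\ph\), with error \(\eta\).

Such relations arise as follows. Sum the kernel of a nested commutator
against a function \(\Phi\). Suppose that on each square \(U(z,20\ell)\),
\(z\in\ell\Z^2\), the function \(\Phi\) is a sum of boundedly many products
\(\prod_if_i(x_i)\) with
\(\prod_i(\|f_i\|_\infty+\ell\|\nabla f_i\|_\infty)\leq s_z\). A partition of
unity then writes the result as a combination of words with total weight
\(C\sum_zs_z\). For a third-order Taylor remainder on scale
\(r\geq\ell^+\), we have \(s_z\leq C(\ell/r)^3\) on \(C(r/\ell)^2\) squares,
so the weight is \(\eta\). In particular, the remainder
\eqref{eq:third-difference} is \(\approx0\) for \(f_i\in\cS_r\). Similarly,
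\eqref{eq:K-gradient} gives, for \(f\in\cS_r\),
\begin{equation}
 K(f,f)\approx\cK(\nabla f\otimes\nabla f),\qquad
 \cK(P):=-\frac12\sum_{x,y}(y-x)\cdot P(x)(y-x)\,K_{xy}.
 \label{eq:K-taylor}
\end{equation}

In the next two lemmas \(r\geq\ell^{++}\), all functions are supported in
one square, and \(\ph\) is admissible on the \(r\)-neighbourhood of that
square.

\begin{lemma}
\label{lem:transfer}
Let \(\chi=W\ph\), where \(W\) is a word of length at most \(30\) with
entries in \(\cS^1_r\). Let \(P\) be a symmetric matrix field with entries
in \(Cr^{-2}\cS_r^1\). Then
\begin{equation}
 \|\cK(P)\chi\|\leq CB\|P\|_{\ell^1}\|\chi\|+\eta .
 \label{eq:transfer-crude}
\end{equation}
If moreover \(E(g)\leq3b\|\nabla g\|^2+o(t)\) with \(b\leq Ct\), and the
vector field \(v\) has entries in \(Cr^{-1}\cS_r^1\), then
\begin{equation}
 \|\cK(v\otimes v)\ph\|\leq3b\|v\|_{\ell^2}^2+o(t).
 \label{eq:transfer-sharp}
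\end{equation}
\end{lemma}

\begin{proof}
Let \(g\in\cS_{\ell^+}\) be centred at the origin, with translates \(g_z\),
and put \(\Gamma_g:=\sum_x\nabla g(x)\otimes\nabla g(x)\). For
\(\theta\in Cr^{-2}\cS^1_r\), equation \eqref{eq:K-taylor} and the bound
\(\ell^+/r\leq\eta\) give
\begin{equation}
 \cK(\theta\Gamma_g)\approx\sum_z\theta(z)K(g_z,g_z).
 \label{eq:translation-average}
\end{equation}

Fix \(z\). Modify each entry of \(W\) by an element of \(C(\ell^+/r)\cC\),
so that it becomes constant on \(U(z,20\ell^+)\). By
\eqref{eq:local-rotation}, the modified word \(W_z\approx W\) commutes with
all scalars supported in \(U(z,10\ell^+)\). Thus \(W_z\ph\) either has norm
at most \(\eta\) or is a multiple of a vector admissible there. The norm of
\(O\) grows in this step by a factor at most \(\exp(t^3)\). This is allowed,
because in all applications \(\ph\) obeys the norm bound of the next
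generation.

Let \(\chi'=W'\ph\) be a second such vector. Since \(A^a(g_z)\) annihilates
\(W_z\ph\), the Cauchy--Schwarz inequality and \eqref{eq:stiffness} give
\[
 |\langle\chi',K(g_z,g_z)\chi\rangle|\leq E(g)\|\chi'\|\|\chi\|+\eta .
\]
This extends to bounded combinations \(W'\) of words. Expanding the
polynomial in \eqref{eq:K-taylor} shows that \(\cK(\theta\Gamma_g)\) is
itself a bounded combination of words of length two with entries in
\(\cS^1_{2r}\). We may therefore take \(\chi'=\cK(\theta\Gamma_g)\chi\), and
\eqref{eq:translation-average} yields
\begin{equation}
 \|\cK(\theta\Gamma_g)\chi\|\leq E(g)\|\theta\|_{\ell^1}\|\chi\|+\eta .
 \label{eq:transfer-basic}
\end{equation}
Choosing three profiles whose matrices \(\Gamma_g\) span the symmetric
matrices proves \eqref{eq:transfer-crude}.

For \eqref{eq:transfer-sharp}, fix \(\delta>0\). Using elongated bumps,
choose finitely many profiles \(g_\nu\) such that every rank-one projection
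is within \(\delta\) of some
\(\Gamma_{g_\nu}/\operatorname{tr}\Gamma_{g_\nu}\). A partition of unity of
mesh \(\delta r\) gives \(v\otimes v=\sum_\nu\theta_\nu\Gamma_{g_\nu}+P'\)
with \(\theta_\nu\geq0\) and \(\|P'\|_{\ell^1}\leq C\delta\). Note that
\(\operatorname{tr}\Gamma_g=\|\nabla g\|^2+O(\eta)\). By
\eqref{eq:transfer-basic} and \eqref{eq:transfer-crude}, the left-hand side
of \eqref{eq:transfer-sharp} is at most
\(3b\|v\|_{\ell^2}^2+C\delta t+o(t)\). Let \(\delta\to0\).
\end{proof}

Define the vectors \(\Xi^{ab}(f,g):=A^a(f)A^b(g)^*\ph\).

\begin{lemma}
\label{lem:sharp-words}
Suppose \(B\geq1\). A word of length \(n\leq4\) with entries in \(\cS_r\)
maps \(\ph\) to a vector of norm at most \(CB^{n/2}\). Moreover, if
\(A_i=A^{a_i}(f_i)\) with \(f_i\in\cS_r\), and \(\Xi_{ij}=A_iA_j^*\ph\), then
\begin{equation}
 \langle\ph,A_1A_2A_3^*A_4^*\ph\rangle
 =\langle\Xi_{41},\Xi_{23}\rangle+\langle\Xi_{31},\Xi_{24}\rangle+O(B^{3/2}).
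 \label{eq:wick}
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:closure} to \(\cG=\{B^{-1/2}A^a(f):f\in\cS_r\}\), with
\(N\leq3\) and \(\Theta=C\). Condition \eqref{eq:closure-b} follows from
\eqref{eq:creation}, \eqref{eq:K-taylor} and \eqref{eq:transfer-crude}.
Condition \eqref{eq:closure-a} follows by commuting \(G\) and \(G'\) to the
right, since the remainders are now \(\approx0\). This proves the first
claim. Next,
\[
 A_2A_3^*A_4^*\ph
 =A_4^*\Xi_{23}+A_3^*\Xi_{24}-[A_4^*,[A_2,A_3^*]]\ph .
\]
Take the inner product with \(A_1^*\ph\). The last term becomes the
expectation of a commutator of length four. This is \(\approx\) a bounded
combination of words of length at most three, so it is \(O(B^{3/2})\).
\end{proof}

\section{A renormalization inequality for the stiffness}
\label{sec:step}

We now build, from a given system, a new one with larger range and smaller
stiffness. The corrections coming from different scales turn out to be
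exactly orthogonal. It then remains to compute their norms, which is
possible on most scales.

\begin{theorem}[Renormalization step]
\label{thm:step}
For every \(\gamma>4\pi\) there is an integer \(\kappa\) with the following
property. Let \(A\) be a tame system of range \(\ell\) and generation
\(j<J\). Let \(m\geq1\) satisfy
\(\ell':=\kappa^m\ell^{++}\leq e^{(1-c)t}\). In each of the following cases
there is a tame system \(A'\), of range \(\ell'\) and generation \(j+1\),
whose stiffness \(E'\) obeys the stated bound.
\begin{enumerate}[label=(\roman*)]
\item If \(E\leq B\) with \(B\geq1\), then \(E'\leq C_1B^2/m\), where
\(C_1\) does not depend on the generation.
\item If \(E(g)\leq3b\|\nabla g\|^2+o(t)\) with \(b\asymp t\), and
\(m\asymp t\), then
\[
 E'(h)\leq3b'\|\nabla h\|^2+o(t),\qquad
 \frac1{b'}=\frac1b+\frac{m\log\kappa}{\gamma b^2}.
\]
\end{enumerate}
\end{theorem}

\subsection{Cross products of generators}
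\label{subsec:construction}

Let \(w(v)=w_0(\log|v|)\) be a radial profile that equals \(1\) for
\(|v|\leq1\) and \(0\) for \(|v|\geq\kappa/4\). Here \(|v|\) is the
Euclidean norm. In polar coordinates,
\[
 \int_{\R^2}|\Delta(v_1w(v))|^2\,dv
 =\pi\int_\R(w_0''+2w_0')^2
 =\pi\int_\R\bigl((w_0'')^2+4(w_0')^2\bigr).
\]
Take \(\kappa\) large and \(w_0\) nearly linear on \([0,\log(\kappa/4)]\).
Then
\begin{equation}
 \int_{\R^2}|\Delta(v_1w(v))|^2\,dv\leq\frac\gamma{\log\kappa}.
 \label{eq:profile}
\end{equation}
For \(1\leq k\leq m\) put \(r_k:=\kappa^{k-1}\ell^{++}\). With a parameter
\(\lambda\in[0,1]\), define
\begin{align}
 X_k^c(h)&:=\frac12\sum_{x,y}\bigl(h(x)-h(y)\bigr)\,
 w\Bigl(\frac{x-y}{r_k}\Bigr)\,\lc_{abc}A_x^aA_y^b,
 \label{eq:X}\\
 A'(h)&:=A(h)-\frac\lambda m\sum_{k=1}^mX_k(h).
 \label{eq:new-system}
\end{align}
Each \(X_k(h)\) is a vector operator and \(X_k(1)=0\). Thus \(A'\) satisfies
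(G1) and has range \(\ell'\). One step changes the two bounds
\((N,\delta)\) in \eqref{eq:bare-norms} to at most
\((e^{3t}N^2,e^{3t}N\delta)\). Hence (G2) and (G3) hold for \(J\)
generations.

Insert a smooth partition of unity of mesh \(r_k\) in the variable \(x\).
This gives \(X_k=\sum_{z\in r_k\Z^2}X_{k,z}\). In \(X_{k,z}\) we may replace
\(h\) by \(h_z\), the product of \(h-h(z)\) with a cutoff on scale \(Cr_k\).
Expand the rest of the kernel in a Fourier series. Then \(X_{k,z}\) is a
rapidly convergent series, with fixed coefficients, of terms
\begin{equation}
 A^a(h_zf)A^b(g)\qquad\text{and}\qquad A^a(f)A^b(h_zg),
 \label{eq:block-terms}
\end{equation}
where \(f\) and \(g\) are profiles, centred at \(z\) and dilated by \(r_k\).

\begin{lemma}
\label{lem:new-tame}
The system \(A'\) is tame.
\end{lemma}

\begin{proof}
Call \(N=\sum_{z\in r\Z^2}u_zT_z\) a \emph{block sum} of scale \(r\) if
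\(\sum u_z^2\leq1\) and each \(T_z\) lies in the absolutely convex hull of
the products \(A^a(f)A^b(g)\), with \(f,g\in\cC\) supported in \(U(z,Cr)\).
The effective resistance between two sites of a square of radius \(r\) is at
most \(C\log r\). Hence the oscillation of a function on such a square is at
most \(C\sqrt t\) times the \(\ell^2\)-norm of its gradient there. For
\(h\in\cC\) it follows that \(h_z\in s_z\cC\) with \(\sum s_z^2\leq Ct\). So
\(X_k(h)\) is \(C\sqrt t\) times a block sum.

It suffices to bound the expectation in \(\ph\) of a product of at most
\(Q_j/2\) operators \(A^\#(f)\), block sums and adjoints of block sums.
Choose a block sum \(N\) of the largest scale present. Passing to the
adjoint product if necessary, we may assume that it is not starred. Commute
it to the right, where it annihilates \(\ph\). By \eqref{eq:local-rotation},
\[
 [A^\#(f),N]=\pm\sum_zu_zf(z)[D^a,T_z]+\sum_zu_z[A^\#(f_z),T_z].
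\]
The first term is twice a block sum of the same scale, which we continue to
move. By the Cauchy--Schwarz inequality, the second is a combination of
words of length three with total weight \(C\sqrt t\).

The commutator with another block sum \(N'\) is
\(\sum_zu_z[N'_z,T_z]\), where \(N'_z\) is the part of \(N'\) near \(z\).
Here \(N'_z\) is \(s_z\) times a block sum and \(\sum s_z^2\leq C\), so the
total weight is bounded. The same holds for \((N')^*\).

Thus one block sum is removed at the price of a factor \(C^{Q_j}t\) and one
more letter. After all have been removed, \eqref{eq:tame} applies. The new
constant is at most \((2^{Q_j}t)^{CQ_j}M\), which stays moderate for \(J\)
generations.
\end{proof}

From now on put \(R:=(\ell')^+\). Let \(h\in\cS_R\) be centred at the
origin, and let \(\ph\) be admissible on \(U(0,10R)\). Set
\(Y_k:=X_k(h)-A(h)\). We regard \(A(h)^*\ph\), \(X_k(h)^*\ph\) and
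\(Y_k^*\ph\) as triples, so that inner products and squared norms include
the sum over the three components.

\begin{lemma}
\label{lem:orthogonality}
The triples \(A(h)^*\ph,\ Y_1^*\ph,\ \ldots,\ Y_m^*\ph\) are mutually
orthogonal. Consequently,
\begin{equation}
 \|A'(h)^*\ph\|^2\leq(1-\lambda)^2\|A(h)^*\ph\|^2
 +\frac{\lambda^2}{m^2}\sum_{k=1}^m\|X_k(h)^*\ph\|^2 .
 \label{eq:pythagoras}
\end{equation}
\end{lemma}

\begin{proof}
Let \(V\) be a vector operator whose support has diameter at most
\(r_k/2\). We have \(A_x^aA_y^bV^c\ph=[A_x^a,[A^b_y,V^c]]\ph\), and the
double commutator vanishes unless the factor \(w\) in \eqref{eq:X} equals
one. Therefore
\[
 \sum_cX_k^c(h)V^c\ph=\frac12\lc_{abc}
 \Bigl([A^a(h),[D^b,V^c]]-[D^a,[A^b(h),V^c]]\Bigr)\ph .
\]
The second term vanishes, because \(\lc_{abc}[A^b(h),V^c]\) is a vector
operator. Since \(\lc_{abc}\lc_{bcd}=2\delta_{ad}\), the first term equals
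\(\sum_aA^a(h)V^a\ph\). We have shown that
\[
 \sum_cY_k^cV^c\ph=0 .
\]
Both \(A(h)^*\) and \(Y_{k'}^*\), for \(k'<k\), are sums of such operators
\(V\). This proves the orthogonality, and in particular
\(\|Y_k^*\ph\|\leq\|X_k(h)^*\ph\|\). Finally use
\(A'(h)=(1-\lambda)A(h)-\frac\lambda m\sum_kY_k\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}(i)]
If \(|z-z'|>Cr_k\), then \(X_{k,z}\) commutes with \(X_{k,z'}^*\) and
annihilates \(\ph\). Hence
\begin{equation}
 \|X_k(h)^*\ph\|^2=\sum_zT_{k,z},\qquad
 T_{k,z}:=\sum_{|z'-z|\leq Cr_k}
 \langle X_{k,z}^*\ph,X_{k,z'}^*\ph\rangle .
 \label{eq:near-blocks}
\end{equation}
Now \(h_z\in C(r_k/R)\cS_{Cr_k}\). By \eqref{eq:block-terms} and
Lemma~\ref{lem:sharp-words}, \(|T_{k,z}|\leq C(r_k/R)^2B^2\). There are at
most \(C(R/r_k)^2\) nonzero terms. Take \(\lambda=1\) in
\eqref{eq:pythagoras}.
\end{proof}

\subsection{Constant coefficients on most scales}
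\label{subsec:homogenization}

Assume now the hypotheses of (ii), and take \(B\asymp t\). By
\eqref{eq:wick}, the sum \eqref{eq:near-blocks} is a quadratic expression
in \(\Xi\). We show that on most scales \(\Xi\) is a second-order
differential operator with locally constant coefficients.

Suppressing the spin indices, define the Hilbert-space-valued fields
\[
 F(x):=\sum_y(y-x)\,[A_x,A_y^*]\ph,\qquad
 Z(x):=\frac12\sum_y(y-x)\otimes(y-x)\,[A_x,A_y^*]\ph .
\]
The zeroth moment \(\sum_y[A_x,A_y^*]\ph=[D,A_x]\ph\) vanishes.

Let \(i=(k,z_i)\) run over \(1\leq k\leq m\) and
\(z_i\in r_k\Z^2\cap U(0,2R)\). Write \(r_i:=r_k\) and \(\omega_i:=r_i/R\).
On each scale \(\sum\omega_i^2\leq C\). For a profile \(u\), put
\(u_i(x):=u((x-z_i)/r_i)\) and
\[
 F_i[u]:=\frac1{r_i}\sum_xu_i(x)F(x),\qquad
 Z_i[u]:=\frac1{r_i^2}\sum_xu_i(x)Z(x).
\]
These are bounded combinations of vectors \(\Xi(f,g)\) with
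\(f,g\in\cS_{Cr_i}\), so their norms are at most \(CB\). For profiles
\(f,g\), Taylor expansion gives
\begin{equation}
 \Xi(f_i,g_i)=F_i[f\nabla g]+Z_i[f\nabla^2g]+O(\eta),
 \label{eq:Xi-taylor}
\end{equation}
with the spatial indices contracted. We average over positions and scales
by \(\Av(a_i):=m^{-1}\sum_i\omega_i^2a_i\).

\begin{lemma}
\label{lem:homogenization}
For every profile \(u\), \(\Av\|F_i[u]\|^2=o(t^2)\). If \(\int u=0\), then
also \(\Av\|Z_i[u]\|^2=o(t^2)\).
\end{lemma}

\begin{proof}
In this proof \(j\) is a second index of the same kind as \(i\). For a
profile \(f\) and \(r_i\leq r_j\), the lattice inner product of
\(\partial_\nu f_i\) and \(\partial_\nu f_j\) is at most
\(C(r_i/r_j)(r_i/r_j+1/r_i)\), and it vanishes unless the supports meet. The
Schur test with weights \(r_i\) gives the Bessel inequality
\begin{equation}
 \sum_i\Bigl\|\sum_x\partial_\nu f_i(x)G(x)\Bigr\|^2
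 \leq C\sum_{x\in U(0,3R)}\|G(x)\|^2
 \label{eq:bessel}
\end{equation}
for every Hilbert-space-valued field \(G\).

We begin with \(Z\). A profile of mean zero is a sum of two derivatives, so
let \(u=\partial_\nu f\). Let \(\widetilde Z\) be the convolution of \(Z\)
with a smooth probability kernel of width \(r_1\). Then
\(\|\widetilde Z(x)\|\leq CB\). Replacing \(Z\) by \(\widetilde Z\) changes
\(Z_i[u]\) by at most \(CBr_1/r_i\). Hence \eqref{eq:bessel} gives
\(\sum_i\omega_i^2\|Z_i[u]\|^2\leq CB^2\), and the average is \(O(B^2/m)\).

Next fix a component \(F^{a_0b_0}_\nu\) of \(F\). Choose
\(g\in C\cS_{4R}\) equal to \(x_\nu/R\) on \(U(0,3R)\), and put
\[
 \chi:=A^{b_0}(g)^*\ph,\qquad
 \chi_i:=A^{a_0}(u_i)\chi=\omega_iF_i[u],\qquad
 \Sigma:=\sum_i\|\chi_i\|^2 .
\]
Then \(\|\chi\|^2\leq CB\) and \(\|\chi_i\|\leq C\omega_iB\), so
\(\Sigma\leq CmB^2\). We must show that \(\Sigma=o(mB^2)\). With
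\(\Psi^a:=\sum_iA^a(u_i)^*\chi_i\) we have
\(\Sigma=\langle\Psi^{a_0},\chi\rangle\). Thus
\begin{equation}
 \frac{\Sigma^2}{CB}\leq\sum_a\|\Psi^a\|^2
 =\sum_{i,j}\langle\chi_j,K(u_j,u_i)\chi_i\rangle
 +\sum_{i,j,a}\langle A^a(u_i)\chi_j,A^a(u_j)\chi_i\rangle .
 \label{eq:gribov}
\end{equation}
Exchanging \(i\) and \(j\) conjugates each term, so it suffices to treat
\(r_i\leq r_j\). Only pairs with \(|z_i-z_j|\leq Cr_j\) contribute. For
fixed \(i\) there are boundedly many such \(j\) on each scale.

The vectors \(\chi_i\), \(A^a(u_i)\chi_j\) and \(A^a(u_j)\chi_i\) are nested
commutators applied to \(\ph\). They depend on \(g\) and \(u_j\) only within
distance \(Cr_i\) of \(z_i\). There \(g\) is a constant, which contributes
nothing, plus an element of \(C\omega_i\cS_{Cr_i}\). Likewise \(u_j\) is a
constant, which acts as a rotation, plus an element of
\(C(r_i/r_j)\cS_{Cr_i}\). Lemma~\ref{lem:sharp-words} gives
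\[
 \|A^a(u_i)\chi_j\|\leq C\omega_iB^{3/2},\qquad
 \|A^a(u_j)\chi_i\|\leq C\omega_i\Bigl(B+\frac{r_i}{r_j}B^{3/2}\Bigr).
\]
The last sum in \eqref{eq:gribov} is therefore at most
\(C(m^2B^{5/2}+mB^3)\).

In the first sum, pairs on the same scale contribute at most \(CmB^3\). For
\(r_i<r_j\), expand \(u_j\) to first order at \(z_i\). Since
\(K(1,\cdot)=0\),
\[
 K(u_j,u_i)\chi_i=r_i\nabla u_j(z_i)\cdot G_i
 +O\bigl((r_i/r_j)^2\omega_iB^2\bigr),
 \qquad
 G_i:=K\Bigl(\frac{x-z_i}{r_i},u_i\Bigr)\chi_i,
\]
and \(\|G_i\|\leq C\omega_iB^2\). The error terms contribute at most
\(CmB^3\) in total. For fixed \(k\), let \(G^{(k)}\) be the field equal to
\(G_i/r_k\) on the cell of side \(r_k\) around \(z_i\), where
\(i=(k,z_i)\). Its squared \(\ell^2\)-norm is at most \(CB^4\). Up to errors
of the same size as before, the main terms with \(r_i=r_k\) add up to
\[
 \sum_{j:\,r_j>r_k}
 \Bigl\langle\chi_j,\sum_x\nabla u_j(x)\cdot G^{(k)}(x)\Bigr\rangle .
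\]
By \eqref{eq:bessel} this is at most \(C\Sigma^{1/2}B^2\leq Cm^{1/2}B^3\).
Summing over \(k\), we obtain
\(\Sigma^2\leq CB^4(m^{3/2}+m^2B^{-1/2})\). Hence
\(\Sigma\leq Ct^{-1/4}mB^2\).
\end{proof}

\subsection{The one-loop coefficient}
\label{subsec:one-loop}

\begin{proof}[Proof of Theorem~\ref{thm:step}(ii)]
Fix a profile \(\theta\) with \(\int\theta^2=1\). For \(p\in\R^2\) put
\(\zeta_i^{ab}(p):=-p\cdot Z_i^{ab}[\theta^2]\,p\). Its trace over the spin
indices is \(\cK(v\otimes v)\ph\) with \(v=\theta_ip/r_i\). By
\eqref{eq:transfer-sharp},
\begin{equation}
 \Bigl\|\sum_a\zeta_i^{aa}(p)\Bigr\|\leq(3b+o(t))\,|p|^2 .
 \label{eq:trace-bound}
\end{equation}
Every entry of \(f\nabla^2g-\theta^2\int f\nabla^2g\) has mean zero.
Thus \eqref{eq:Xi-taylor} and Lemma~\ref{lem:homogenization} give, for all
profiles \(f,g\),
\begin{equation}
 \Av\Bigl\|\Xi^{ab}(f_i,g_i)-\int_{\R^2}
 \overline{\widehat f(p)}\,\widehat g(p)\,\zeta_i^{ab}(p)\,
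 \frac{dp}{(2\pi)^2}\Bigr\|^2=o(t^2).
 \label{eq:constant-coefficients}
\end{equation}

Consider the term \(T_i\) in \eqref{eq:near-blocks}. Replacing \(h\) by its
affine approximation at \(z_i\) changes it by \(O(\omega_i^3B^2)\). In units
of \(r_i\), the kernel in \eqref{eq:X} then becomes the odd function
\[
 \sigma_i(v):=(\alpha_i\cdot v)\,w(v),\qquad
 \alpha_i:=r_i\nabla h(z_i),\qquad|\alpha_i|\leq C\omega_i .
\]
Expand \(T_i\) in the series \eqref{eq:block-terms}. Apply \eqref{eq:wick}
and then \eqref{eq:constant-coefficients} to each term. The errors can be
summed by dominated convergence, since the coefficients decay rapidly and
Lemma~\ref{lem:sharp-words} bounds each term.

The sum over \(z'\) removes the partition of unity from the second kernel.
The two pairings in \eqref{eq:wick} then agree, because
\(\lc_{abc}\sigma_i(x-y)\) is symmetric under \((x,a)\leftrightarrow(y,b)\).
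What remains is translation invariant, apart from the partition function in
the first kernel, whose integral is one. Using
\(\lc_{abc}\lc_{a'b'c}=\delta_{aa'}\delta_{bb'}-\delta_{ab'}\delta_{a'b}\),
we find
\[
 T_i=\frac12\int_{\R^2}|\widehat\sigma_i(p)|^2
 \biggl(\Bigl\|\sum_a\zeta_i^{aa}(p)\Bigr\|^2
 -\sum_{a,b}\|\zeta_i^{ab}(p)\|^2\biggr)\frac{dp}{(2\pi)^2}
 +\omega_i^2e_i,\qquad\Av|e_i|=o(t^2).
\]
By the Cauchy--Schwarz inequality, the bracket is at most
\(\frac23\|\sum_a\zeta_i^{aa}(p)\|^2\). By \eqref{eq:trace-bound} this is at
most \((6b^2+o(t^2))|p|^4\). Plancherel's theorem and \eqref{eq:profile}
bound the main term by
\((3b^2+o(t^2))\gamma|\alpha_i|^2/\log\kappa\). On each scale,
\(\sum|\alpha_i|^2=\|\nabla h\|^2+o(1)\). Hence
\[
 \frac1m\sum_{k=1}^m\|X_k(h)^*\ph\|^2
 \leq\frac{3\gamma b^2}{\log\kappa}\|\nabla h\|^2+o(t^2).
\]
Also \(\|A(h)^*\ph\|^2\leq3b\|\nabla h\|^2+o(t)\), by \eqref{eq:creation},
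\eqref{eq:K-taylor} and \eqref{eq:transfer-sharp}. Now
\eqref{eq:pythagoras} gives
\[
 E'(h)\leq3\Bigl((1-\lambda)^2b+\lambda^2\frac{\gamma b^2}{m\log\kappa}\Bigr)
 \|\nabla h\|^2+o(t).
\]
The minimum of the bracket over \(\lambda\in[0,1]\) is \(b'\).
\end{proof}

\section{From small stiffness to decay of correlations}
\label{sec:decay}

We iterate part (ii) of Theorem~\ref{thm:step} until the stiffness is a
small fraction of \(t\). Part (i) then converges quadratically and needs
only a small additional fraction of the scales. Once the stiffness is
small, each annulus around \(y\) contributes a small factor.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put \(\delta:=\varepsilon/4\), \(\gamma:=4\pi+\delta\) and
\(b_0:=t/(4\pi+\varepsilon)\geq\rho\beta\). Define
\(\delta_0\in(0,1/10)\) by \((\gamma+\delta)b_0=(1-5\delta_0)t\).

By Lemmas~\ref{lem:bare-stiffness} and~\ref{lem:bare-tame}, part (ii)
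applies to the bare system with \(b=b_0\). Apply it repeatedly with
\(m_j=\lceil\delta b_j/\log\kappa\rceil\). We may then take
\(b_{j+1}=\gamma b_j/(\gamma+\delta)\). For any fixed \(\delta_1>0\), a
bounded number of steps gives \(E\leq\delta_1t\). The logarithm of the range
is then at most
\[
 \delta\sum_jb_j+o(t)\leq(\gamma+\delta)b_0+o(t)=(1-5\delta_0)t+o(t).
\]

Next put \(B_1:=\delta_1t\) and \(n_j:=2^{-j}\delta_0t/\log\kappa\). Apply
part (i) with \(m=\lceil n_j\rceil\) for \(j=1,2,\ldots\), as long as
\(B_j\geq1\). With \(x_j:=C_1B_j/n_j\) we may take \(B_{j+1}=x_jB_j\), so
that \(x_{j+1}=2x_j^2\). Choose \(\delta_1\) so small that
\(x_1\leq1/4\). After at most \(\log_2\log t+C\) steps we have \(E\leq1\).
One more step, with \(B=1\) and
\(m=\lceil\delta_0t/\log\kappa\rceil\), produces a tame system \(A\) of
generation less than \(J\) with
\[
 E\leq C/t,\qquad\ell^{++}\leq e^{(1-2\delta_0)t}.
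\]

Let \(n:=\lfloor\delta_0t/\log10\rfloor\) and
\(R_i:=10^ie^{(1-2\delta_0)t}\) for \(1\leq i\leq n\). Choose
\(h_i\in C\cS_{R_i}\), centred at \(y\) and equal to one on \(U(y,R_i/2)\).
Put
\[
 \chi_{n+1}:=\psi,\qquad\chi_i:=A^3(h_i)^*\chi_{i+1}.
\]
By \eqref{eq:local-rotation},
\([A^3(h_i),(O_1O_2)^L]=-\mathrm iq(O_1O_2)^L\). Since \(A^3(h_i)\psi=0\),
\begin{equation}
 |\langle O_1O_2\rangle|\leq|\langle\chi_i,(O_1O_2)^L\psi\rangle|
 \leq\|\chi_i\|\,\|O_1\|\,\|O_2\|
 \qquad\text{for every }i.
 \label{eq:charge}
\end{equation}
The products occurring here have norm at most \(\exp(t^3)\), so the omitted
errors are negligible compared with \(t^{-t}\).

The functions \(h_{i+1},\ldots,h_n\) are constant on \(U(y,5R_i)\). Hence,
if \(\|\chi_{i+1}\|\geq t^{-n/3}\), the normalized vector \(\chi_{i+1}\) is
admissible on \(U(y,3R_i)\). Equations \eqref{eq:creation},
\eqref{eq:K-taylor} and \eqref{eq:transfer-crude} then give
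\(\|\chi_i\|^2\leq(C/t)\|\chi_{i+1}\|^2\). It follows that
\(\|\chi_i\|\leq t^{-n/3}\) for some \(i\), and \eqref{eq:charge} proves the
first assertion.

For the second, use
\(\langle\Sp_y\cdot\Sp_x\rangle=\frac32\langle S^+_yS^-_x\rangle\) for
\(x\neq y\). Apply the first assertion with \(t=\log|x-y|\) whenever this is
allowed, and the trivial bound otherwise.
\end{proof}

\section{Exponential decay through a Lee--Yang inequality}
\label{sec:heisenberg}

It remains to pass from Theorem~\ref{thm:general} to exponential decay for
the Heisenberg models. We use their loop representation and an inequality
for four points on one loop.

\subsection{Loops and a four-point inequality}
\label{subsec:loops}

We recall the representation from
\cite{Toth1993,AizenmanNachtergaele1994,Ueltschi2013}. Replace each site by
\(2S\) slots carrying spin \(1/2\). For every pair of slots at neighbouring
sites, place Poisson marks of rate \(1/2\) on the time circle \([0,\beta)\).
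At time zero, permute the slots of each site uniformly. For the
ferromagnet, a mark exchanges two vertical lines and represents a
transposition. For the antiferromagnet, first rotate the odd sites by
\(\pi\) about the third axis. A mark then joins the two lines below it and
the two lines above it, and represents the operator
\(|{\uparrow\downarrow}+{\downarrow\uparrow}\rangle
 \langle{\uparrow\downarrow}+{\downarrow\uparrow}|\).

The lines form loops. We orient them upwards, except at the odd sites of
the antiferromagnet, where they run downwards. Each loop has weight two,
and \(\mathbb P\) denotes the resulting probability measure. If operators
\(s^\pm\) are inserted at slot-time points, a loop containing insertions
has weight one when the signs alternate along it, and weight zero
otherwise. Write \(p\conn q\) if \(p\) and \(q\) lie on one loop. If \(p\)
lies above \(y\) at time \(\tau\), and \(q\) above \(z\ne y\) at time zero,
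then
\begin{equation}
 2S^2\,\mathbb P(p\conn q)=|G(\tau)|,\qquad
 G(\tau):=\frac{\Tr\bigl(e^{-(\beta-\tau)H}S_y^+e^{-\tau H}S_z^-\bigr)}
 {\Tr e^{-\beta H}} .
 \label{eq:loop-correlation}
\end{equation}
The probability depends on the two times only through their difference.

\begin{lemma}
\label{lem:lee-yang}
Let \(\mu\) be the unnormalized loop measure with finitely many additional
deterministic marks, and let \(|\mu|\) be its total mass. Then
\begin{multline*}
 |\mu|\;\mu(p_1,p_2,p_3,p_4\text{ lie on one loop in this order})\\
 \leq\mu(p_1\conn p_2)\,\mu(p_3\conn p_4)
 +\mu(p_1\conn p_4)\,\mu(p_3\conn p_2).
\end{multline*}
\end{lemma}

\begin{proof}
Call a multiaffine polynomial \emph{stable} if it is zero or has no zeros
when all its variables have positive real part. We use two known facts.
First, a convex combination of a stable polynomial and the polynomial
obtained by exchanging two of its variables is stable \cite{BBL2009}.
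Second, if \(P_0+P_1u+P_2v+P_3uv\) is stable, then so is \(P_0+P_3\). This is
Asano's contraction \cite{Asano1970}, transported from the disc by the
Cayley transform and combined with Hurwitz's theorem.

Associate with a matrix its bilinear form, evaluated on the product vectors
\(\bigotimes(1,u_i)\) and \(\bigotimes(1,v_i)\). Products and traces of
matrices correspond to contractions. The identity gives
\(\prod(1+u_iv_i)\), which is stable. By the first fact, so is any convex
combination of the identity and a transposition. Uniform permutations are
limits of products of these. The corresponding combination for an
antiferromagnetic mark is obtained by substituting \((1/v_2,1/u_2)\) for
\((u_2,v_2)\) and multiplying by \(u_2v_2\), so it is stable too. Finally,
\(1+zs^\pm\) gives \(1+v(u+z)\) or \(1+u(v+z)\), which are stable in
\((u,v,z)\).

Insert \(1+z_is^+\) at \(p_1,p_3\) and \(1+z_is^-\) at \(p_2,p_4\). By the
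Trotter formula and Hurwitz's theorem, the trace
\[
 |\mu|+g_{12}z_1z_2+g_{14}z_1z_4+g_{32}z_3z_2+g_{34}z_3z_4+Wz_1z_2z_3z_4
\]
is stable. Here \(g_{ij}=\frac12\mu(p_i\conn p_j)\), and \(W\) is at least
half the measure of the event in the statement. Put \(z_i=a_iu\) with
\(a_i>0\). The resulting polynomial in \(u^2\) has only real zeros, so
\(4|\mu|Wa_1a_2a_3a_4\leq(\sum g_{ij}a_ia_j)^2\). Optimizing over the
\(a_i\) gives
\[
 |\mu|W\leq\bigl(\sqrt{g_{12}g_{34}}+\sqrt{g_{14}g_{32}}\bigr)^2
 \leq2(g_{12}g_{34}+g_{14}g_{32}).\qedhere
\]
\end{proof}

\subsection{Completion of the proof}
\label{subsec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:heisenberg}]
Let \(g(y,z)\) be the supremum of \(\mathbb P(p\conn q)\) over all points
\(p\) above \(y\) and \(q\) above \(z\). Put
\(t:=\max\{t_1,(4\pi+\varepsilon)\rho\beta\}\), with a large constant
\(t_1\), and \(R:=\lceil e^t\rceil+1\). We first claim that
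\begin{equation}
 g(y,z)\leq Ct^{-ct}\qquad\text{if }|y-z|\geq R-1 .
 \label{eq:initial-scale}
\end{equation}
The function \(G\) in \eqref{eq:loop-correlation} is bounded and analytic on
the strip \(0\leq\operatorname{Re}\tau\leq\beta\). On the boundary it is a
correlation of \(S_z^-\) with a real-time evolution of \(S_y^+\). For
\(|\operatorname{Im}\tau|\leq\beta t\), the Lieb--Robinson bound
approximates this evolution, up to \(e^{-t^2}\), by an operator of charge
one supported within distance \(e^{t/2}\) of \(y\). By
Theorem~\ref{thm:general}, \(|G(\tau)e^{(\tau/\beta)^2}|\leq Ct^{-ct}\) on
the whole boundary. The maximum principle proves \eqref{eq:initial-scale}.

Now let \(|y-z|>2R\). If \(p\conn q\), then the loop starting from \(p\)
passes a mark taking it to distance \(R\) from \(y\), then a mark taking it
to distance \(2R\), and then \(q\). Let \(p_2\) and \(p_3\) be the points
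just after these marks. By the Mecke formula, \(\mathbb P(p\conn q)\) is at
most the integral, over the positions of the two marks, of
\[
 \mu(p,p_2,p_3,q\text{ lie on one loop in this order}).
\]
Here \(\mu\) is the loop measure with the two marks added, divided by the
original partition function. The positions have total measure at most
\(C\beta^2R^2\). A mark changes the number of loops by at most one, so the
density of \(\mu\) with respect to \(\mathbb P\) lies between \(1/4\) and
\(4\).

An added mark affects only the loops through its endpoints. Hence
\eqref{eq:initial-scale} bounds both \(\mu(p\conn p_2)\) and
\(\mu(p_3\conn p_2)\) by \(Ct^{-ct}\). For the same reason,
\(\mu(p_3\conn q)\) and \(\mu(p\conn q)\) are at most
\(C\max_{|y'-y|\leq2R}g(y',z)\). Lemma~\ref{lem:lee-yang} gives
\[
 g(y,z)\leq C\beta^2R^2t^{-ct}\max_{|y'-y|\leq2R}g(y',z)
 \leq\frac14\max_{|y'-y|\leq2R}g(y',z),
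\]
provided \(t_1\) is large. The maximum over \(y\) of
\(2^{|y-z|/2R}g(y,z)\) is therefore attained within distance \(2R\) of
\(z\), and it is at most \(2\). By \eqref{eq:loop-correlation},
\(|\langle\Sp_y\cdot\Sp_z\rangle|\leq3S^2g(y,z)\). Thus
\(\xi\leq2R/\log2\). Inserting the two values of \(\rho\) and adjusting
\(\varepsilon\) proves the upper bounds.

For the lower bound, consider the antiferromagnet on an even torus. Let
\(\widehat C(k)\) be the Fourier transform of
\(\langle S_0^3S_x^3\rangle\), and put \(\mathbf Q:=(\pi,\pi)\) and
\(e(k):=2-\cos k_1-\cos k_2\). The infrared bound of Dyson, Lieb and Simon,
combined with Anderson's bound on the energy, gives for \(k\ne\mathbf Q\)
\[
 \widehat C(k)\leq
 \Bigl(\frac{S(S+\frac14)\,e(k)}{6\,e(k-\mathbf Q)}\Bigr)^{1/2}
 +\frac1{2\beta e(k-\mathbf Q)};
\]
see \cite{DLS1978,NevesPerez1986,KLS1988}. The mean of \(\widehat C\) is
\(S(S+1)/3\). The mean of \((e(k)/e(k-\mathbf Q))^{1/2}\) over the Brillouin
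zone is \(1.393\ldots\). For \(S\geq1\), the mean of the first term is
therefore at most \(S(S+1)/3-c\). For \(|k-\mathbf Q|\leq s<1/2\) we use
instead \(\widehat C(k)\leq C(1+\xi_{\mathrm{AF}}^2)\). Letting the torus
grow, we obtain
\[
 c\leq Cs^2(1+\xi_{\mathrm{AF}}^2)+C\beta^{-1}\log(1/s).
\]
The choice \(s=e^{-c'\beta}\), with \(c'\) small, completes the proof.
\end{proof}

\end{document}
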